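\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\p}{\mathbf p}
\newcommand{\mass}{\mathbf M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\sH}{\mathsf H}
\newcommand{\Iq}{\mathcal A_Q(\R^n)}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\spt}{spt}
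\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

\title[Semicalibrated currents without center manifolds]{Regularity of semicalibrated currents without center manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Spolaor's theorem that the singular set of an $m$-dimensional current in a $C^{3,\eps_0}$ manifold, semicalibrated by a $C^{2,\eps_0}$ form, has Hausdorff dimension at most $m-2$. The proof constructs no center manifold and no frequency function, and it does not quote Almgren's strong approximation theorem. It reduces the problem to a linear first order system for the differences of the sheets.
\end{abstract}

\maketitle

This paper gives a short proof of the sharp bound on the dimension of the singular set of a semicalibrated current.

\begin{definition}
Let $\Sigma$ be a submanifold of $\R^{m+n}$. A $C^1$ $m$-form $\omega$ on $\Sigma$ is a \emph{semicalibration} if its comass is everywhere at most $1$. An integral $m$-current $T$ supported in $\Sigma$ is \emph{semicalibrated} by $\omega$ if $\omega(\vec T)=1$ holds $\|T\|$-almost everywhere.
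\end{definition}

A point of $\spt T\setminus\spt\partial T$ is regular if, near it, $T$ is an integer multiple of an embedded $C^2$ submanifold. The remaining points of $\spt T\setminus\spt\partial T$ form $\Sing(T)$.

\begin{theorem}[Spolaor \cite{Spo}]\label{t:main}
Let $\eps_0>0$, let $\Sigma$ be of class $C^{3,\eps_0}$, and let the $m$-current $T$ be semicalibrated by a form $\omega$ of class $C^{2,\eps_0}$. Then $\dim_{\cH}\Sing(T)\le m-2$.
\end{theorem}

Almost complex cycles are the model example, and complex varieties show that the bound is sharp. In dimension two the singularities are isolated: see \cite{Tau,RT,BR} for special forms and \cite{DSS2} for the general case.

For area minimizing currents the bound is Almgren's theorem \cite{Alm}, reproved by De Lellis and Spadaro \cite{DS3,DS4,DS5}. The proof in \cite{Spo} adapts their scheme, which has three long components: a strong approximation theorem, a center manifold with its normal approximation, and a frequency function on each interval of flattening. The rectifiability of $\Sing(T)$, proved in \cite{MPSS}, builds on the same scheme. For area minimizing currents, Krummel and Wickramasekera \cite{KW} need the center manifold only at a special class of branch points. The recent results on stationary varifolds \cite{OA1,OA2} also glue local graphs into a center and study a frequency on it.

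We avoid all three components by using that semicalibration is a \emph{first order} condition. The integrand ``area minus $\omega$'' is nonnegative and vanishes on $T$, so its gradient vanishes on every sheet. The proof has two steps.

\begin{itemize}
\item[(L)] Let $H(r)$ be the $L^2$ error of the best fit of $T$, in a cylinder of radius $r$, by one smooth graph that almost solves the Euler--Lagrange system. Fits at different radii are never glued. We show that, on slightly smaller cylinders than the one of radius $R$, the function $H$ is comparable to the $L^2$ norm of a $Q$-valued solution of a linear first order system with Lipschitz coefficients. All errors are of size $H(R)^{1+\gamma}$.
\item[(UC)] If the singular set is too large, it is thick at a positive fraction of the dyadic radii around some singular point. A blow-up shows that $H$ drops by an arbitrarily large factor at each small thick radius, so $H$ vanishes to infinite order. A Carleman inequality for the linear system then gives $H(r)=0$ for some $r>0$, and the point is regular.
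\end{itemize}

Several of the ideas have antecedents.
\begin{itemize}
\item[(i)] Improving a reference graph by solving the linearized equation for the average of the sheets comes from Brena, De Lellis and Franceschini \cite{BDF}. It is also used in \cite{OA1,OA2}, and it is related to the interpolating functions of \cite{Spo}.
\item[(ii)] Lemma \ref{l:lip} is the slicing approximation of \cite{DS3}, based on \cite{AK,JS}. We truncate an $L^1$ maximal function at every level, as Lewis \cite{Lew} does for elliptic systems. Hirsch and Spolaor \cite{HS} derived strong approximation from a Gehring lemma for two-valued stationary graphs.
\item[(iii)] Carleman inequalities were applied to pseudoholomorphic currents in \cite{Tau,RT}, and to Dirichlet-stationary $Q$-valued maps by Halavati and Spolaor \cite{HaS}. Brena and Decio \cite{BD} proved unique continuation for an area minimizing current with infinite order of contact with a fixed minimal surface.
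\item[(iv)] The blow-up to a Dir-minimizer is Almgren's. Our capacity argument is a variant of the one in \cite{DS5}, and the calibration argument for the limit is in the spirit of \cite{Spa}.
\end{itemize}
The results we use without proof are the classical theory of currents and of varifolds with bounded mean curvature, Schauder estimates, and the linear theory of $Q$-valued maps. The argument needs the form $\omega$, so it does not cover general area minimizing currents.

We begin with two elementary observations, both found in \cite{DSS1}. Let $\mathbf q$ be the nearest point projection onto $\Sigma$ and $\Pi_q$ the orthogonal projection onto $T_q\Sigma$. Then $p\mapsto \Pi_{\mathbf q(p)}^*\omega_{\mathbf q(p)}$ is a $C^{2,\eps_0}$ semicalibration on a neighborhood of $\Sigma$, and it semicalibrates $T$. So we may take $\Sigma$ to be an open subset of $\R^{m+n}$. Next, the functional $S\mapsto\mass(S)-S(\omega)$ is nonnegative and vanishes at $T$. Differentiating it along a flow gives
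\begin{equation}\label{e:var}
\int \dv_{\vec T}X\,d\|T\|=\int d\omega(X\wedge\vec T)\,d\|T\|
\end{equation}
for every $C^1$ field $X$ with compact support disjoint from $\spt\partial T$.

If $m=1$, then $\vec T$ agrees a.e.\ with the $C^1$ vector field dual to $\omega$. In a flow box $T$ is then a finite sum of parallel segments, so $\Sing(T)=\emptyset$. From now on $m\ge2$, $\eps_0<1$ and $\alpha:=\eps_0/2$.

\subsection*{Plan of the paper}
Section \ref{s:prel} collects the tools and describes the first order system. Part 1 is step (L): Section \ref{s:statement} states the main estimate and Section \ref{s:proofs} proves it. Part 2 is step (UC): Section \ref{s:point} selects the point, Section \ref{s:blowup} proves the infinite order decay, and Section \ref{s:uc} proves unique continuation and concludes.

\section{The first order system}\label{s:prel}

\subsection{Notation and classical facts}
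Points of $\R^m\times\R^n$ are written $(x,y)$, and $\p$ is the projection onto $\pi_0=\R^m\times\{0\}$. Balls of $\R^m$ and of $\R^{m+n}$ are denoted by $B_r(x)$ and $\B_r(p)$, and $\bC_r=B_r\times\R^n$. The Hausdorff content $\cH^s_\infty$ is the infimum of $\sum(\operatorname{diam}E_i)^s$ over all countable covers. Recall that it is upper semicontinuous under Hausdorff convergence of compact sets. H\"older norms are never rescaled. A constant is \emph{geometric} if it depends only on $m,n,Q,\eps_0$, and $C$ denotes such a constant unless we say otherwise.

By \eqref{e:var}, $T$ has locally bounded mean curvature. We use the following standard consequences at points outside $\spt\partial T$; see \cite{Sim,Whi}.
\begin{itemize}
\item The ratio $e^{C\|d\omega\|_0r}\|T\|(\B_r(p))/|B_r|$ is nondecreasing. Its limit $\Theta(T,p)$ is at least $1$ on $\spt T$, and is upper semicontinuous, also along converging rescalings.
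\item Rescalings at $p$ subconverge to tangent cones $S$, which are cycles calibrated by $\omega_p$. The masses converge, and the supports converge locally in the Hausdorff sense.
\item The \emph{spine} $\{q:\Theta(S,q)\ge\Theta(S,0)\}$ is a linear subspace along which $S$ is invariant. The points at which every tangent cone has a spine of dimension at most $m-2$ form a set of dimension at most $m-2$.
\end{itemize}
If the spine contains orthonormal vectors $e_1,\dots,e_{m-1}$, then $S$ is an integer multiple of a plane. Indeed $\vec S=e_1\wedge\dots\wedge e_{m-1}\wedge w$ a.e., where $w$ is the only unit vector with $\omega_p(e_1,\dots,e_{m-1},w)=1$. So $\vec S$ is constant, and since $S$ is a cone it lies in the plane that $\vec S$ spans.

For a $Q$-valued map $w=\sum_l\cur{w_l}$ with values in $\Iq$ we write $\bar w=Q^{-1}\sum_lw_l$. Linear operations act sheet by sheet, and quadratic expressions are summed over the sheets. From \cite{DS1} we use Lipschitz extension, Rademacher's theorem, the compact Sobolev embedding, and the Lusin-type approximation of $W^{1,2}$ maps by Lipschitz ones. The graph of a Lipschitz $Q$-valued map is an integral current without interior boundary \cite{DS2}. For a constant linear map $L$, the functional $\int|L\,Dw|^2$ is lower semicontinuous along sequences that are bounded in $W^{1,2}$ and converge in $L^2$ \cite{DFS}. Finally we use Almgren's theorem for the linear problem.

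\begin{theorem}[{\cite[Theorem 0.9 and Proposition 3.22]{DS1}}]\label{t:linear}
Let $w$ minimize the Dirichlet energy on a connected open subset of $\R^m$, with $\bar w=0$ and $w\not\equiv Q\cur0$. Then $w$ is continuous and $\dim_\cH\{w=Q\cur0\}\le m-2$.
\end{theorem}

\subsection{The defect}
For an $n\times m$ matrix $A$ put $\vec A=(e_1+Ae_1)\wedge\dots\wedge(e_m+Ae_m)$, and define the \emph{defect}
\[
\cF(x,y,A):=|\vec A|-\omega_{(x,y)}(\vec A)\ge0 .
\]
We write $\nabla\cF=(\cF_y,\cF_A)$, and $[\ph]$ denotes evaluation at $(x,\ph(x),D\ph(x))$. The Euler--Lagrange operator of $\cF$ is
\[
\cN(\ph):=\dv\big(\cF_A[\ph]\big)-\cF_y[\ph].
\]
Since $\cF\ge0$, we have
\begin{equation}\label{e:first}
\cF=0\ \text{ and }\ \nabla\cF=0\quad\text{at $(x,y,A)$, whenever $\omega_{(x,y)}$ calibrates the graph of $A$.}
\end{equation}

\begin{lemma}\label{l:hessian}
Let $g=I+A^TA$, $a=\sqrt{\det g}\,g^{-1}$ and $b=(I+AA^T)^{-1}$. There are skew-symmetric $n\times n$ matrices $\tilde c^{ij}=-\tilde c^{ji}$, depending on $(x,y,A)$, such that for every matrix $Z$ with columns $Z_i$
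\[
(\cF_{AA}Z)^i=(a^{ij}b-\tilde c^{ij})Z_j .
\]
\end{lemma}

\begin{proof}
Along a rank-one line $A+t\,w\otimes\xi$ the $m$-vector $\vec A$ is affine in $t$. So the term with $\omega$ has zero second derivative. The second derivative of $|\vec A|$ is the squared norm of the part of $d\vec A/dt$ orthogonal to $\vec A$, divided by $|\vec A|$, and this equals $(a^{ij}\xi_i\xi_j)(bw\cdot w)$. Thus the symmetric bilinear form $a\otimes b-\cF_{AA}$ has a quadratic form that vanishes on rank-one matrices. By polarization it is antisymmetric in each of its two pairs of indices.
\end{proof}

\subsection{Two integral estimates}
A \emph{coefficient pair} $(a,c)$ on a ball of $\R^m$ consists of a symmetric matrix field $\frac12I\le a\le2I$ and skew-symmetric $n\times n$ matrix fields $c^{ij}=-c^{ji}$, with $|c|+\Lip(a)+\Lip(c)$ bounded by a geometric constant. We associate to it the operator and the quadratic form
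\[
(Pw)^i:=(a^{ij}-c^{ij})\,\partial_jw,\qquad \mathsf q(Z):=Z_i\cdot(a^{ij}-c^{ij})Z_j .
\]

\begin{lemma}
Let $w$ be a $Q$-valued $W^{1,2}$ map. For Lipschitz, compactly supported matrix fields $\Gamma^{ij}=-\Gamma^{ji}$ and functions $\chi$,
\begin{gather}
\int\partial_iw\cdot\Gamma^{ij}\partial_jw=-\int w\cdot(\partial_i\Gamma^{ij})\,\partial_jw,\label{e:null}\\
\int\chi^2|Dw|^2\le C\int\chi^2|Pw|^2+C\int(\chi^2+|D\chi|^2)|w|^2.\label{e:cacc}
\end{gather}
\end{lemma}

\begin{proof}
For Lipschitz $w$ and smooth $\Gamma$, \eqref{e:null} is Stokes' theorem on the graph of $w$ for the form $(y\cdot\Gamma^{ij}dy)\wedge\iota_{e_j}\iota_{e_i}dx$. The general case follows by approximation. For \eqref{e:cacc}, write $a^{ij}\partial_iw\cdot\partial_jw=\partial_iw\cdot(Pw)^i+\partial_iw\cdot c^{ij}\partial_jw$, and use \eqref{e:null} with $\Gamma=\chi^2c$ and Young's inequality.
\end{proof}

\part{Fits and linearization}

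\section{Linearization: the main estimate}\label{s:statement}

Throughout, $\eps_1>0$ is a small geometric constant.

\begin{definition}\label{d:fit}
A map $\ph\in C^{2,\alpha}(\overline B_r,\R^n)$ is a \emph{fit on $B_r$ with error $h\ge0$} if
\[
\int_{\bC_r}|y-\ph(x)|^2\,d\|T\|\le h^2,\qquad
\|\cN(\ph)\|_{C^\alpha(B_r)}\le h,\qquad
\|\ph\|_{C^{2,\alpha}(B_r)}+h^{1/2}\le\eps_1 .
\]
We let $H(r)$ be the least error of a fit on $B_r$, and $\ph_r$ a fit with this error.
\end{definition}

The term $h^{1/2}$ in the last condition leaves room to correct a fit: a correction that halves the error is again a fit.

\begin{assumption}\label{a:flat}
The form $\omega$ is a semicalibration on $\B_3$ with $\omega_0(\vec\pi_0)=1$ and $\|D\omega\|_{C^{1,\eps_0}}\le\eps_1$. The current $T$ is semicalibrated by $\omega$ and concentrated in $B_1\times\{|y|\le1\}$. It has no boundary in $\bC_1$, and
\[
\p_\sharp T=Q\cur{B_1},\qquad \mass(T)\le2Q|B_1| .
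\]
There is a fit on $B_1$.
\end{assumption}

Fits restrict to smaller balls, so $H$ is defined and nondecreasing on $(0,1]$. The least error is attained by the Arzel\`a--Ascoli theorem.

\begin{proposition}[Linearization]\label{p:lin}
There are geometric constants $\gamma,\kappa,R_0>0$, with $\kappa\le\gamma/(m+3)$ and $\gamma<1$, for which the following holds under Assumption \ref{a:flat}. Let $R\le R_0$ and $h:=H(R)$ satisfy $0<h^\kappa\le R^2$, and put $R':=R-h^\kappa$. Then on $B_{R'}$ there are a coefficient pair $(a,c)$ and a Lipschitz $Q$-valued map $v$ with $\bar v=0$ such that:
\begin{itemize}
\item[(i)] $|a-I|\le C|D\ph_R|$, and $\mathsf q(Z)\ge-CR^{1/3}|Z|^2$ for all $Z$.
\item[(ii)] $|Pv|\le C|v|+e$, where $\|e\|_{L^2(B_{R'})}\le h^{1+\gamma}$.
\item[(iii)] For every $r\le R'$,
\[
\|v\|_{L^2(B_r)}\le CH(r)+Ch^{1+\gamma},\qquad H(r)\le C\|v\|_{L^2(B_r)}+Ch^{1+\gamma}.
\]
\item[(iv)] Let $\rho:=h^{1+\gamma}$ and $s\in[m-2,m]$. Removing from $\{\Theta(T,\cdot)\ge Q\}\cap\B_{R/4}$ a set of $\cH^s_\infty$-content at most $h^\gamma$ leaves a set $\Upsilon$ such that, for all $(x,y),(x',y')\in\Upsilon$,
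\[
|v|\le C\rho\ \text{ on }B_\rho(x),\qquad |y-y'|\le C(|x-x'|+\rho).
\]
\end{itemize}
\end{proposition}

\section{Linearization: proofs}\label{s:proofs}

Write $\ph=\ph_R$ and $z=y-\ph(x)$. Let $\vec\ph(x)$ be the unit $m$-vector orienting the graph of $\ph$, and let $\tau=|\vec T-\vec\ph(x)|\le2$ be the tilt. Put
\[
\sigma=h^{1/(m+2)},\qquad\delta=h^\kappa/5,\qquad D_i=B_{R-i\delta},\qquad\bD_i=D_i\times\R^n,
\]
so that $D_5=B_{R'}$. We will choose $\kappa<1/(4m+8)$. The constant $R_0$ is chosen last, so $h$ is as small as we need. In particular $\delta\ge\sigma^{1/4}$, and geometric constants can be absorbed into positive powers of $h$.

\subsection{Height and tilt}

\begin{lemma}\label{l:tilt}
We have $|z|\le\sigma$ on $\spt T\cap\bD_1$, and $E:=\int_{\bD_1}\tau^2\,d\|T\|\le C\delta^{-2}h^2$.
\end{lemma}

\begin{proof}
If $|z(p)|>\sigma$ at some $p\in\spt T\cap\bD_1$, then $|z|\ge\sigma/2$ on $\B_{\sigma/4}(p)$. Monotonicity gives $h^2\ge\sigma^{m+2}/C=h/C$, which is false.

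Let $z^k$ be the components of $z$ and set
\[
W^k(p,\xi)=\dv_\xi\nabla z^k(p)-d\omega_p(\nabla z^k\wedge\xi).
\]
The field $\nabla z^k$ is normal to the graph of $\ph$. On that graph, $W^k(\cdot,\vec\ph)$ is therefore the density of the first variation of $\int\cF$ in the direction $\nabla z^k$, and so is bounded by $C|\cN(\ph)|\le Ch$. Since $W^k$ is Lipschitz in $(y,\xi)$, we get $|W^k(p,\vec T)|\le C(h+|z|+\tau)$.

The tangential gradient $|\nabla^Tz|$ is comparable to $\min_\pm|\vec T\pm\vec\ph|$. As $\omega(\vec T)=1$ and $\omega(\vec\ph)\ge0$, we have $|\vec T+\vec\ph|\ge1/C$. Hence $|\nabla^Tz|$ is comparable to $\tau$.

Take a cutoff $\chi\in C^1_c(B_R)$, equal to $1$ on $D_1$, with $|D\chi|\le C/\delta$. Testing \eqref{e:var} with $\chi^2z^k\nabla z^k$ gives
\[
\int\Big(\chi^2|\nabla^Tz|^2+2\chi z^k\,\nabla^T\chi\cdot\nabla^Tz^k+\chi^2z^kW^k(p,\vec T)\Big)\,d\|T\|=0 .
\]
Young's inequality and $\int_{\bC_R}|z|^2\,d\|T\|\le h^2$ conclude the proof.
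\end{proof}

\subsection{Lipschitz approximation at every level}
Let $t_0=\sigma^{1/4}$, let $t_1$ be a small geometric constant, and let $c_0=1/(4Q+4)$. For $t\in[t_0,t_1]$ define measures on $D_1$ by
\[
\nu(B)=\int_{\p^{-1}(B)}\tau\,d\|T\|,\qquad\nu_t(B)=\int_{\p^{-1}(B)\cap\{\tau>c_0t\}}\tau\,d\|T\|,
\]
and set
\[
K_t=\{x\in D_2:\nu(B_\varrho(x))\le t|B_\varrho|\ \text{ for all }\varrho\le2\sigma/t\},\qquad U_t=D_2\setminus K_t .
\]
Note that $4\sigma/t\le\delta$.

\begin{lemma}\label{l:lip}
\begin{itemize}
\item[(a)] We have $\tau\le t$ $\|T\|$-a.e.\ over $K_t$. There is a $Q$-valued map $f_t$ on $D_2$, with $\Lip(f_t)\le Ct$ and $|f_t|\le C\sigma$, such that the graph current $G_t$ of $\ph+f_t$ coincides with $T$ over $K_t$.
\item[(b)] The set $U_t$ is covered by balls $B^i\subset D_1$ of radius at most $2\sigma/t$, with bounded overlap, such that $|B^i|+\|T\|(\p^{-1}(B^i))\le Ct^{-1}\nu_t(B^i)$.
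\end{itemize}
\end{lemma}

\begin{proof}
Since $dx(\vec T)\ge\frac12-\tau$, every Borel set $B\subset D_1$ satisfies
\begin{equation}\label{e:mass}
\|T\|(\p^{-1}(B))\le2Q|B|+2\nu(B).
\end{equation}
If $\nu(B)>t|B|$, this gives $\|T\|(\p^{-1}(B))\le(2Q+2)\nu(B)/t$. Hence $\nu(B)-\nu_t(B)\le c_0t\|T\|(\p^{-1}(B))\le\nu(B)/2$. Besicovitch's covering theorem now gives (b).

On $K_t$ we have $\nu\le t\,dx$. By \eqref{e:mass}, $\|T\|$ does not charge cylinders over null subsets of $K_t$. By the area formula, for a.e.\ $x\in K_t$ the slice $T_x$ of $T$ by $\p$ consists of points at which $\tau\le t$. Their multiplicities are therefore positive, and they add up to $Q$. So the values of $z$ on $T_x$ define a point $f_t(x)\in\Iq$.

Let $\phi$ be a smooth $1$-Lipschitz function on $\R^n$ and $u_\phi(x)=T_x(\phi(z))$. For $\chi\in C_c^1(D_1)$, the condition $\partial T=0$ gives
\[
\int u_\phi\,\partial_i\chi\,dx=-T\big(\chi\,d(\phi(z))\wedge\iota_{e_i}dx\big).
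\]
As $dz$ vanishes on the plane $\vec\ph$, it follows that $|Du_\phi|\le C\nu$. The maximal function estimate for $BV$ functions gives $|u_\phi(x)-u_\phi(x')|\le Ct|x-x'|$ at Lebesgue points $x,x'\in K_t$ with $|x-x'|\le\sigma/t$. Let $\phi$ range over a countable dense family. By Kantorovich duality, $f_t(x)$ and $f_t(x')$ are at distance at most $Ct|x-x'|$, for $x,x'$ outside a null set. For $|x-x'|>\sigma/t$ the same bound follows from $|z|\le\sigma$.

Extend $f_t$ to $D_2$ and project its values onto $\{|z|\le\sigma\}$. Over $K_t$, the currents $G_t$ and $T$ have the same slices and charge no cylinder over a null set. So they coincide there.
\end{proof}

\subsection{Higher integrability of the tilt}

\begin{lemma}\label{l:gehring}
There is a geometric $\beta\in(0,\alpha]$ such that $\int_{\bD_3}\tau^{2+\beta}\,d\|T\|\le C\sigma^{\beta/4}E$.
\end{lemma}

\begin{proof}
Take $\chi\in C^1_c(D_2)$ with $0\le\chi\le1$, $\chi=1$ on $D_3$ and $|D\chi|\le C/\delta$. Consider the form $\Psi=\chi\,(\omega-\langle\vec\ph,\cdot\rangle)$. For a unit simple $m$-vector $\xi$,
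\[
\Psi(\xi)\le\tfrac12\chi\,|\xi-\vec\ph|^2,\qquad\text{with equality for }\xi=\vec T .
\]
Fix $t\in[t_0,t_1]$. In $\bD_2$ the current $S=T-G_t$ has no boundary and is concentrated over $U_t$. Since $\nu_t(D_1)\le CE/t$, Lemma \ref{l:lip}(b) gives $\mass(S)\le Ct^{-2}E$.

Collapse $S$ vertically onto the graph of $\ph$. The image is zero, because $\p_\sharp S=0$, and points move by at most $C\sigma$. By the homotopy formula,
\[
|S(\Psi)|\le C\sigma\|d\Psi\|_0\,\mass(S)\le C\sigma\delta^{-1}t^{-2}E .
\]
The tilt of $G_t$ is at most $Ct$. Therefore
\[
\int_{\p^{-1}(U_t)}\chi\tau^2\,d\|T\|\le Ct^2\int_{U_t}\chi\,dx+C\sigma\delta^{-1}t^{-2}E .
\]
On each $B^i$ the oscillation of $\chi$ is at most $C\sigma/(t\delta)$. So Lemma \ref{l:lip}(b) gives
\[
t^2\int_{U_t}\chi\,dx\le Ct\int\chi\,d\nu_t+C\sigma\delta^{-1}\nu_t(D_1).
\]
Since $\tau\le t$ over $K_t$, we conclude that
\begin{equation}\label{e:level}
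\int_{\{\tau>t\}}\chi\tau^2\,d\|T\|\le Ct\int_{\{\tau>c_0t\}}\chi\tau\,d\|T\|+C\sigma\delta^{-1}t^{-2}E .
\end{equation}
This holds trivially for $t\in[t_1,2]$ as well, because $\tau\le2$. Multiply \eqref{e:level} by $\beta t^{\beta-1}$ and integrate over $[t_0,2]$. With $C$ independent of $\beta\in(0,1)$,
\[
\int\chi\tau^{2+\beta}\,d\|T\|-t_0^\beta E\le C\beta\int\chi\tau^{2+\beta}\,d\|T\|+C\sigma\delta^{-1}t_0^{-2}E .
\]
Choose $\beta\le\alpha$ with $C\beta\le\frac12$, and recall that $t_0=\sigma^{1/4}\le\delta$.
\end{proof}

\subsection{Proof of Proposition \ref{p:lin}}
Set
\[
\gamma=\frac{\beta}{20(m+2)},\qquad\kappa=\frac{\gamma}{10(m+3)},
\]
so that $\sigma^{\beta/4}E\le Ch^{2+5\gamma-2\kappa}$. Let $f=f_{t_1}$, $K=K_{t_1}\cap D_4$, $U=D_4\setminus K$ and $J=|f|+|Df|$. We take $t_1$ and $\eps_1$ so small that the area element of each sheet of $\ph+f$ is at most $1+1/(4Q)$.

By Lemma \ref{l:lip}(b), $|U|+\|T\|(\p^{-1}(U))\le C\nu_{t_1}(D_3)\le C\int_{\bD_3}\tau^{2+\beta}\,d\|T\|$. Moreover $|Df_l|\le C\tau$ on each sheet over $K$, and $|f|\le C\sigma$. Lemma \ref{l:gehring} therefore yields
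\begin{equation}\label{e:super}
|U|+\|T\|(\p^{-1}(U))+\int_{D_4}J^{2+\beta}\le h^{2+4\gamma},\qquad\|f\|_{L^2(D_4)}\le Ch .
\end{equation}

For each sheet define
\begin{equation}\label{e:taylor}
\cE_l=(\cE_l^y,\cE_l^A):=\nabla\cF[\ph]+\nabla^2\cF[\ph]\,(f_l,Df_l).
\end{equation}
By \eqref{e:first}, $\nabla\cF[\ph+f_l]=0$ a.e.\ on $K$. Taylor's formula gives $|\cE_l|\le CJ^{1+\eps_0}\le CJ^{1+\beta/2}$ there, while $|\cE_l|\le C$ on $U$. By \eqref{e:super},
\begin{equation}\label{e:err}
\|\cE\|_{L^2(D_4)}\le Ch^{1+2\gamma}.
\end{equation}
We use \eqref{e:taylor} twice. Subtracting its average gives the system for $v$, and the average itself gives a better fit.

\medskip
\noindent\emph{Proof of} (i) \emph{and} (ii). Evaluate $a,b,\tilde c$ of Lemma \ref{l:hessian} along $\ph$. They are bounded and Lipschitz, and $|a-I|\le C|D\ph|$. Put
\[
v_l=b^{1/2}(f_l-\bar f),\qquad c^{ij}=b^{-1/2}\tilde c^{ij}b^{-1/2}.
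\]
Then $(a,c)$ is a coefficient pair. By \eqref{e:taylor},
\[
\cF_{AA}[\ph]\,D(f_l-\bar f)+\cF_{Ay}[\ph]\,(f_l-\bar f)=\cE^A_l-\bar\cE^A .
\]
Hence $|Pv|\le C|v|+C|\cE|$, and (ii) follows from \eqref{e:err}.

By \eqref{e:super} and $h\le R^{2/\kappa}$, we have $J\le R$ on a subset of $K$ of positive measure. At a.e.\ such point $\cF[\ph]\le CR$, by \eqref{e:first}. Since $\cF[\ph]$ is Lipschitz, $\cF[\ph]\le CR$ on all of $B_R$. For $|Z|=1$, Taylor's formula for $\cF(x,\ph,D\ph\pm tZ)\ge0$ gives
\[
0\le CR+t^2\cF_{AA}[\ph](Z,Z)+Ct^3\qquad(0<t\le1).
\]
Take $t=R^{1/3}$. As $\mathsf q(Z)=\cF_{AA}[\ph](b^{-1/2}Z,b^{-1/2}Z)$, this proves (i).

\medskip
\noindent\emph{Proof of} (iii). On $K\cap B_r$ we have $\sum_l|f_l-\bar f|^2\le\sum_l|\ph+f_l-\ph_r|^2$, and the integral of the right side over $K\cap B_r$ is at most $H(r)^2$. With \eqref{e:super} this gives the first inequality.

For the second, let $\cL$ be the linearization of $\cN$ at $\ph$. Averaging \eqref{e:taylor} gives, in the sense of distributions on $D_4$,
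\[
\cN(\ph)+\cL\bar f=\dv\bar\cE^A-\bar\cE^y .
\]
The Hessian $\nabla^2\cF[\ph]$ is within $C\eps_1$ of the form $|Z|^2-Z_i\cdot\tilde c^{ij}(0,0,0)Z_j$. By \eqref{e:null} and Poincar\'e's inequality, $-\cL$ is uniformly coercive on $W^{1,2}_0(D_4)$. Let $\zeta\in\bar f+W^{1,2}_0(D_4)$ solve $\cL\zeta=-\cN(\ph)$. By \eqref{e:err},
\begin{equation}\label{e:zeta}
\|\zeta-\bar f\|_{L^2(D_4)}\le Ch^{1+2\gamma}.
\end{equation}
In particular $\|\zeta\|_{L^2(D_4)}\le Ch$. The coefficients of $\cL$ are bounded in $C^{1,\alpha}$ under the divergence and in $C^\alpha$ outside it. The interior Schauder estimates \cite[Chapter 5]{GM} give
\[
\|\zeta\|_{C^{2,\alpha}(D_5)}\le C\delta^{-m-3}h\le Ch^{1-\gamma/10}.
\]

We can write $\cN(\ph)=\Gamma_1[\ph]D^2\ph+\Gamma_0[\ph]$ with $\Gamma_0,\Gamma_1\in C^{1,2\alpha}$. For $t\in[0,1]$, the difference $D\Gamma_i[\ph+t\zeta]-D\Gamma_i[\ph]$ is bounded in $C^{2\alpha}$ and is at most $C\|\zeta\|_{C^1}^{2\alpha}$ in size. By interpolation its $C^\alpha$ norm is at most $C\|\zeta\|_{C^1}^\alpha$. Since $\cN(\ph)+\cL\zeta=0$, it follows that
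\[
\|\cN(\ph+\zeta)\|_{C^\alpha(D_5)}\le C\|\zeta\|_{C^{2,\alpha}(D_5)}^{1+\alpha}\le h^{1+\gamma}.
\]
Moreover, \eqref{e:super} and \eqref{e:zeta} give, for $r\le R'$,
\[
\int_{\bC_r}|y-\ph-\zeta|^2\,d\|T\|\le C\int_{B_r}\sum_l|f_l-\zeta|^2+Ch^{2+4\gamma}\le C\|v\|^2_{L^2(B_r)}+Ch^{2+4\gamma}.
\]
So $\ph+\zeta$ satisfies the first two conditions of Definition \ref{d:fit} on $B_r$ with error $h':=C\|v\|_{L^2(B_r)}+h^{1+\gamma}$. If $h'\le h/2$ it satisfies the third as well, because $Ch^{1-\gamma/10}+(h/2)^{1/2}\le h^{1/2}$. In that case $H(r)\le h'$. Otherwise $H(r)\le h\le2h'$.

\medskip
\noindent\emph{Proof of} (iv). Remove the points $p$ with $\|T\|(\B_\rho(p)\cap\p^{-1}(U))\ge\frac14|B_\rho|$. By \eqref{e:super} they are covered by at most $Ch^{2+4\gamma}\rho^{-m}$ balls of radius $2\rho$. Their content is thus at most $Ch^{2+4\gamma}\rho^{-2}\le h^\gamma$.

Let $p=(x,y)$ be one of the remaining points. Monotonicity gives $\|T\|(\B_\rho(p))\ge(Q-\frac14)|B_\rho|$, so the part of $T$ over $K$ has mass at least $(Q-\frac12)|B_\rho|$ in $\B_\rho(p)$. This exceeds $(Q-1)(1+\frac1{4Q})|B_\rho|$. Hence over some point of $K\cap B_\rho(x)$ all $Q$ sheets lie in $\B_\rho(p)$. As the sheets are Lipschitz, $|\ph+f_l-y|\le C\rho$ on $B_\rho(x)$ for every $l$. Both assertions of (iv) follow.\qed

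\part{The contradiction argument}

\section{The contradiction point}\label{s:point}

We suppose from now on that Theorem \ref{t:main} fails.

\begin{assumption}\label{a:contra}
There is $s\in(m-2,m-1)$ with $\dim_\cH\Sing(T)>s$.
\end{assumption}

The usual density theorem would give one sequence of radii at which the singular set is large. We need a positive fraction of all dyadic radii.

\begin{lemma}\label{l:thick}
Let $\Xi\subset\R^N$ with $\dim_\cH\Xi>s>0$. There are $p\in\Xi$, constants $\eta,\vartheta>0$ and radii $r_k\downarrow0$ such that, for all $k,j\ge1$, at least $\vartheta j$ of the $j$ radii $r=r_k,r_k/2,\dots,2^{1-j}r_k$ satisfy
\[
\cH^s_\infty(\Xi\cap\B_{r/4}(p))\ge\eta r^s .
\]
\end{lemma}

\begin{proof}
Fix $s'\in(s,\dim_\cH\Xi)$ and $\vartheta=(s'-s)/(4N)$. We may assume $\Xi\subset[0,1)^N$ and $\cH^{s'}_\infty(\Xi)>0$. Call a half-open dyadic cube $L$, of side $\ell(L)$, \emph{light} if $\Xi\cap L$ is covered by dyadic cubes $L_i\subsetneq L$ with $\sum\ell(L_i)^s\le\ell(L)^s$. Otherwise call it \emph{heavy}. A heavy cube satisfies $\cH^s_\infty(\Xi\cap L)\ge c(N,s)\ell(L)^s$. Let $n(p,j)$ be the number of heavy cubes in $[0,1)^N$ of side greater than $2^{-j}$ that contain $p$.

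Given $j$, start from $[0,1)^N$. Replace each cube of side greater than $2^{-j}$ by such a cover if it is light, and by its $2^N$ children if it is heavy. After at most $j$ rounds, $\Xi$ is covered by cubes of side at most $2^{-j}$. Give a cube the weight $\ell(L)^s2^{-Nk}$, where $k$ counts the heavy cubes from which it descends in this process. The total weight never increases, so it is at most $1$. A final cube containing $p$ has $k\le n(p,j)$. Therefore
\[
\cH^{s'}_\infty\big(\{p\in\Xi:n(p,j)<2\vartheta j\}\big)\le C\,2^{2N\vartheta j}2^{-(s'-s)j}=C\,2^{-(s'-s)j/2}.
\]
This is summable in $j$, so some $p\in\Xi$ has $n(p,j)\ge2\vartheta j$ for all large $j$.

We finish with the selection argument of Pliss. The sequence $n(p,j)-\vartheta j$ tends to infinity, so there are infinitely many indices $j_k$ at which it is not larger than at any later index. Then $n(p,j_k+j)-n(p,j_k)\ge\vartheta j$ for all $j$. Take $r_k=8\sqrt N\,2^{-j_k}$.
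\end{proof}

Given $Q$, $s$ and $\eta$, we call a radius $r$ \emph{thick} if
\[
\cH^s_\infty\big(\{\Theta(T,\cdot)\ge Q\}\cap\B_{r/4}\big)\ge\eta r^s .
\]

\begin{proposition}[Contradiction point]\label{p:point}
Under Assumption \ref{a:contra} there are an integer $Q\geq 1$ and $\eta,\vartheta>0$ with the following property. For every $R_*\in(0,1)$ we can translate, rotate, dilate and restrict $T$ so that Assumption \ref{a:flat} holds and
\begin{itemize}
\item[(a)] $0\in\Sing(T)$, and $Q\cur{\pi_0}$ is a tangent cone at $0$;
\item[(b)] $H(R_*)^\kappa\le R_*^2$;
\item[(c)] for every $j$, at least $\vartheta j$ of the radii $R_*,R_*/2,\dots,2^{1-j}R_*$ are thick.
\end{itemize}
\end{proposition}

\begin{proof}
Outside a set of dimension at most $m-2$, every point has a planar tangent cone and hence an integer density. So for some $Q$ the set $\Xi=\Sing(T)\cap\{\Theta(T,\cdot)=Q\}$ has dimension greater than $s$. Apply Lemma \ref{l:thick} and move $p$ to the origin.

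Along a subsequence, the rescalings of $T$ by $1/r_k$ converge to a cone $S$, and the closures of $r_k^{-1}\Xi\cap\B_{1/4}$ converge to a compact set of content at least $\eta$. By upper semicontinuity of the density, this set lies in the spine of $S$. The spine thus has dimension at least $m-1$, and after a rotation $S=Q\cur{\pi_0}$.

The rescalings of $T$ by $R_*/r_k$ converge to $Q\cur{\pi_0}$ too, and the corresponding forms converge in $C^{2,\eps_0}$ to a constant form calibrating $\pi_0$. Restrict these rescalings to $B_1\times\{|y|\le1\}$. For large $k$, convergence of supports and the constancy theorem give Assumption \ref{a:flat}, and $\ph=0$ is a fit on $B_1$ with error tending to zero. Take $k$ large.
\end{proof}

\section{Blow-up and decay at thick radii}\label{s:blowup}

\begin{proposition}\label{p:decay}
For every $\theta>0$ there is $R_\theta\in(0,R_0]$, depending only on $\theta,s,\eta$ and geometric constants, with the following property. Under Assumption \ref{a:flat}, if $R\le R_\theta$ is thick and $H(R)^\kappa\le R^2$, then $H(R/2)\le\theta H(R)$.
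\end{proposition}

\begin{proof}
Otherwise there are counterexamples $T_k,\omega_k$ with $R_k\to0$ and $h_k=H(R_k)>0$. Apply Proposition \ref{p:lin} to each, and set $w_k(x)=R_k^{m/2}h_k^{-1}v(R_kx)$ on $B_{3/4}$. By (iii), for large $k$,
\[
\|w_k\|_{L^2(B_{3/4})}\le C,\qquad\|w_k\|_{L^2(B_{1/2})}\ge\theta/C .
\]

\emph{Step 1: the limit is minimizing.} Along a subsequence, the rescaled coefficient pairs converge uniformly to a constant pair $(a,c)$. By (i), its form $\mathsf q$ is nonnegative. By (ii), the rescaled operators satisfy $\|P_kw_k\|_{L^2(B_{3/4})}\to0$. By \eqref{e:cacc}, $w_k$ is bounded in $W^{1,2}(B_{2/3})$. So it subconverges in $L^2(B_{2/3})$ to a map $w$ with $\bar w=0$, which is not identically $Q\cur0$ on $B_{1/2}$. By lower semicontinuity $Pw=0$, and hence $\mathsf q(Dw)=0$.

Let $u$ agree with $w$ outside a compact subset of $B_{2/3}$. Apply \eqref{e:null} to $u$ and to $w$ with $\Gamma=\chi c$, where $\chi$ is a cutoff equal to $1$ near that subset. This shows that $\int\partial_iu\cdot c^{ij}\partial_ju=\int\partial_iw\cdot c^{ij}\partial_jw$. Therefore
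\[
\int a^{ij}\partial_iu\cdot\partial_ju-\int a^{ij}\partial_iw\cdot\partial_jw=\int\mathsf q(Du)\ge0 .
\]
After a linear change of the variable $x$, Theorem \ref{t:linear} applies. So $w$ is continuous and
\begin{equation}\label{e:zero}
\cH^s\big(\{w=Q\cur0\}\cap B_{1/2}\big)=0 .
\end{equation}

\emph{Step 2: points of density $Q$ persist.} Let $\Upsilon_k$ be the set of (iv), rescaled by $1/R_k$, and let $\rho_k=h_k^{1+\gamma}/R_k\to0$. Since $h_k^\gamma R_k^{-s}\to0$, thickness gives $\cH^s_\infty(\Upsilon_k)\ge\eta/2$. For $(x,y),(x',y')\in\Upsilon_k$ we have
\begin{equation}\label{e:persist}
|w_k|\le Ch_k^\gamma\ \text{ on }B_{\rho_k}(x),\qquad|y-y'|\le C(|x-x'|+\rho_k).
\end{equation}

Discard the points $(x,y)\in\Upsilon_k$ with $\int_{B_\varrho(x)}|Dw_k|^2>\Lambda\varrho^s$ for some $\varrho\in[\rho_k,\frac14]$. By Vitali's covering lemma, their projections are covered by balls $B_{5\varrho_i}(x_i)$ with $\varrho_i\ge\rho_k$ and $\sum\varrho_i^s\le C/\Lambda$. By \eqref{e:persist}, the part of $\Upsilon_k$ over each ball has diameter at most $C\varrho_i$. So for a large $\Lambda$, independent of $k$, the remaining set $\Upsilon_k'$ has content at least $\eta/4$.

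Let $(x,y)\in\Upsilon'_k$. Apply Poincar\'e's inequality to $|w_k|$ on the dyadic balls between $B_{\rho_k}(x)$ and $B_\varrho(x)$, and sum. Since $s>m-2$, this gives
\[
\frac1{|B_\varrho|}\int_{B_\varrho(x)}|w_k|\le Ch_k^\gamma+C(s)\Lambda^{1/2}\varrho^{(s-m+2)/2}\qquad(\rho_k\le\varrho\le\tfrac14).
\]
Let $\Upsilon_\infty$ be a Hausdorff limit of the closures of the sets $\Upsilon_k'$. It has content at least $\eta/4$, and by \eqref{e:persist} it is a Lipschitz graph over its projection. So $\cH^s(\p(\Upsilon_\infty))>0$. Letting $k\to\infty$ and then $\varrho\to0$ above, we find $w=Q\cur0$ on $\p(\Upsilon_\infty)$. This contradicts \eqref{e:zero}.
\end{proof}

\begin{corollary}\label{c:infinite}
Define $\theta_0$ by $\theta_0^{\vartheta\kappa}=\frac14$, and apply Proposition \ref{p:point} with $R_*=R_{\theta_0}$. Then $H(r)=O(r^k)$ as $r\to0$, for every $k$.
\end{corollary}

\begin{proof}
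We claim that $H(2^{-j}R_*)^\kappa\le(2^{-j}R_*)^2$ for all $j$. For $j=0$ this is (b). Suppose it holds for all indices below $j$. Then Proposition \ref{p:decay} applies at each thick radius among $R_*,\dots,2^{1-j}R_*$, and at the other radii $H$ does not increase as the radius is halved. By (c), $H(2^{-j}R_*)\le\theta_0^{\vartheta j}H(R_*)$, which proves the claim.

Now let $\theta\in(0,1)$ be arbitrary. By the claim, Proposition \ref{p:decay} applies with this $\theta$ at all but finitely many of the thick radii $2^{-j}R_*$. Hence $H(2^{-j}R_*)\le C(\theta)\,\theta^{\vartheta j}$.
\end{proof}

\section{Carleman inequality and unique continuation}\label{s:uc}

\begin{theorem}\label{t:uc}
Let Assumption \ref{a:flat} hold, and let $Q\cur{\pi_0}$ be a tangent cone at $0$. If $H(r)=O(r^k)$ for every $k$, then $H(r)=0$ for some $r>0$.
\end{theorem}

For $0<|x|\le e^{-2}$ we put $t=\log(1/|x|)$ and $\psi=t+1/t$. With primes denoting derivatives in $t$, we have $\frac34\le\psi'\le1$ and $\psi''=2t^{-3}$.

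\subsection{The Carleman inequality}

\begin{lemma}\label{l:carleman}
For every $C_1$ there are $\bar r,C>0$ with the following property. Let $(a,c)$ be a coefficient pair on a ball $B_r$ with $r\le\bar r$. Let $v$ be a Lipschitz $Q$-valued map that equals $Q\cur0$ outside a compact annulus in $B_r\setminus\{0\}$, centered at $0$, on which $|a-I|\le C_1|x|$. Then for every $\lambda\ge1$
\[
\lambda\int t^{-3}e^{2\lambda\psi}|v|^2\,dx\le C\int|x|^2e^{2\lambda\psi}|Pv|^2\,dx .
\]
\end{lemma}

\begin{proof}
Define
\[
\hat a=\frac{a^{ij}x_ix_j}{|x|^2},\qquad X^j=\frac{x_ia^{ij}}{\hat a},\qquad Y^j=\frac{x_ic^{ij}}{\hat a},
\]
and write $X=X^j\partial_j$ and $Y=Y^j\partial_j$. Then $X^jx_j=|x|^2$ and $Y^jx_j=0$, so $Xt=-1$ and $Y$ commutes with radial functions. On the annulus $\hat a=1+O(|x|)$ and $D\hat a=O(1)$. Hence $X^j$ and $Y^j$ differ from $x_j$ and $Y_0^j:=x_ic^{ij}(0)$ by $O(|x|^2)$, and their derivatives differ by $O(|x|)$. In particular
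\begin{equation}\label{e:div}
\partial_i(|x|^{-m}X^i)=O(|x|^{1-m}),\qquad\partial_i(|x|^{-m}Y^i)=O(|x|^{1-m}).
\end{equation}

Let $\Phi=\lambda\psi-mt/2$, $w=e^\Phi v$ and $d\mu=|x|^{-m}dx$, so that $e^{2\Phi}d\mu=e^{2\lambda\psi}dx$. We have
\[
e^\Phi\,\hat a^{-1}x_i(Pv)^i=Xw+(\Phi'w-Yw).
\]
Squaring, and keeping only the cross term,
\begin{equation}\label{e:cross}
C\int|x|^2e^{2\lambda\psi}|Pv|^2\,dx\ge\int\Phi'\,X|w|^2\,d\mu-2\int Xw\cdot Yw\,d\mu .
\end{equation}
Integrating by parts and using \eqref{e:div} and $|\Phi'|\le C\lambda$, the first term on the right is at least $\int(2\lambda t^{-3}-C\lambda|x|)|w|^2\,d\mu$.

The second term is a null Lagrangian. Since the matrices $Y^j$ are skew-symmetric,
\[
2\,Xw\cdot Yw\,|x|^{-m}=\partial_iw\cdot\Gamma^{ij}\partial_jw,\qquad\Gamma^{ij}:=|x|^{-m}(X^iY^j-X^jY^i).
\]
We compute
\[
\partial_i\Gamma^{ij}=\partial_i(|x|^{-m}X^i)Y^j-X^j\partial_i(|x|^{-m}Y^i)+|x|^{-m}(X^i\partial_iY^j-Y^i\partial_iX^j).
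\]
This is $O(|x|^{2-m})$, by \eqref{e:div} and because $x_i\partial_iY_0^j=Y_0^j$. So \eqref{e:null} bounds the second term in \eqref{e:cross} by
\[
C\int|x|^2|w||Dw|\,d\mu\le C\lambda\int|x||w|^2\,d\mu+\frac C\lambda\int|x|^3|Dw|^2\,d\mu .
\]
Now $|Dw|\le e^\Phi(|Dv|+C\lambda|v|/|x|)$. Applying \eqref{e:cacc} to $v$, with $\chi=|x|^{3/2}e^{\lambda\psi}$ on the annulus, gives
\[
\int|x|^3|Dw|^2\,d\mu\le C\int|x|^3e^{2\lambda\psi}|Pv|^2\,dx+C\lambda^2\int|x||w|^2\,d\mu .
\]
Altogether
\[
\int(2\lambda t^{-3}-C\lambda|x|)\,e^{2\lambda\psi}|v|^2\,dx\le C\int|x|^2e^{2\lambda\psi}|Pv|^2\,dx .
\]
Choose $\bar r$ so that $C|x|\le t^{-3}$ on $B_{\bar r}$.
\end{proof}

\subsection{A three cylinder inequality}
In this subsection and the next we assume the hypotheses of Theorem \ref{t:uc}, and suppose for contradiction that $H>0$ on $(0,1]$. Constants may now depend on $T$.

\begin{lemma}\label{l:slope}
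If $R$ is small, $r\le R$ and $H(R)\le r^{m/2+2}$, then $|D\ph_R|\le Cr$ on $B_r$.
\end{lemma}

\begin{proof}
Since $\p_\sharp\|T\|\ge dx$, we have $\|\ph_R-\ph_r\|_{L^2(B_r)}\le2H(R)\le2r^{m/2+2}$. Both maps have bounded second derivatives, so by interpolation
\begin{equation}\label{e:compare}
|\ph_R-\ph_r|+r|D\ph_R-D\ph_r|\le Cr^2\quad\text{on }B_r .
\end{equation}
This applies to all small $r$ with $R\in[r,2r]$. Summing over dyadic radii, we find an affine map $\ell$ with $|\ph_r-\ell|+r|D\ph_r-D\ell|\le Cr^2$ on $B_r$. Hence $\int_{\B_r}|y-\ell(x)|^2\,d\|T\|\le Cr^{m+4}$. As $Q\cur{\pi_0}$ is a tangent cone at $0$, this forces $\ell=0$. So $|D\ph_r|\le Cr$ on $B_r$, and \eqref{e:compare} concludes the proof.
\end{proof}

For large $u$ put $\sH(u):=H(r)$, where $r$ is the radius at which $\psi=u$. The function $\sH$ is positive and nonincreasing, and it is $O(e^{-ku})$ for every $k$.

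\begin{lemma}\label{l:three}
Let $u_0\le u_1\le u_2$ with $u_0$ large, and put $h=\sH(u_0)$. If $\lambda\ge1$ and $2\lambda e^{u_2}h^\kappa\le1$, then
\[
\sH(u_1)\le C\lambda u_2^2\Big(e^{-\lambda(u_1-u_0)}h+e^{\lambda(u_2-u_1)}\big(\sH(u_2)+h^{1+\gamma}\big)\Big).
\]
\end{lemma}

\begin{proof}
We may assume $u_1\ge u_0+2/\lambda$, since otherwise the claim follows from $\sH(u_1)\le h$. Let $R\ge r_1\ge r_2$ be the radii corresponding to $u_0,u_1,u_2$. Then $r_2\ge e^{-u_2}\ge2\lambda h^\kappa$, and $h^\kappa\le R^2$ because $R$ is small. Let $v$ and $(a,c)$ be given by Proposition \ref{p:lin} at the radius $R$.

Let $\chi$ be the piecewise linear function of $\psi$ that equals $1$ on $[u_0+2/\lambda,u_2]$ and vanishes outside $[u_0+1/\lambda,u_2+1/\lambda]$. Then $|x||D\chi|\le C\lambda$. The support of $\chi$ lies in the annulus $r_2/4\le|x|\le Re^{-1/\lambda}$, and $Re^{-1/\lambda}<R-R/(2\lambda)\le R'$. Since $h\le r_2^{1/\kappa}\le r_2^{m/2+2}$, Lemma \ref{l:slope} and (i) give $|a-I|\le C|x|$ on this annulus.

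Apply Lemma \ref{l:carleman} to $\chi v$. By (ii), $|P(\chi v)|\le C\chi|v|+\chi e+C|D\chi||v|$. The contribution of the first term is absorbed by the left side, because $|x|^2t^3$ is small. On $B_{r_1}\setminus B_{r_2}$ we have $\chi=1$, $\psi\ge u_1$ and $t\le u_2$. Therefore
\[
u_2^{-3}e^{2\lambda u_1}\|v\|^2_{L^2(B_{r_1}\setminus B_{r_2})}\le C\lambda\Big(e^{2\lambda u_0}\|v\|^2_{L^2(B_{R'})}+e^{2\lambda u_2}\big(\|v\|^2_{L^2(B_{r_2})}+h^{2+2\gamma}\big)\Big).
\]
Add $u_2^{-3}e^{2\lambda u_1}\|v\|^2_{L^2(B_{r_2})}$ to both sides, and use (iii) at the radii $R'$, $r_1$ and $r_2$.
\end{proof}

\subsection{Proof of Theorem \ref{t:uc}}
Let $q=\sqrt{1+\gamma}$. For large $j$ define
\[
u_j=\sup\{u:\sH(u)\ge e^{-q^j}\},\qquad\Delta_j=q^{j+1}-q^j,\qquad d_j=\frac{u_{j+1}-u_j}{\Delta_j}\ge0 .
\]
Since $\sH>0$, we have $u_j\to\infty$. Since $\sH$ decays faster than every exponential, $u_j=o(q^j)$, and so $d_j\to0$.

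Suppose that $j$ is large and
\begin{equation}\label{e:start}
d_{j-1}\ge q^{-2j}.
\end{equation}
Let $\lambda=(1+j^{-2})/d_{j-1}$, so that $1\le\lambda\le2q^{2j}$. Apply Lemma \ref{l:three} at three points tending to $u_{j-1}$ from above, to $u_j$ from below, and to $u_{j+1}$ from above. At these points $\sH$ is, respectively, at most $e^{-q^{j-1}}$, at least $e^{-q^j}$, and at most $e^{-q^{j+1}}$. In particular $h^{1+\gamma}\le e^{-q^{j+1}}$. The hypothesis $2\lambda e^{u_2}h^\kappa\le1$ of the lemma holds for large $j$, because $u_{j+1}=o(q^j)$. In the limit we obtain
\[
1\le Cq^{4j}\Big(e^{-\Delta_{j-1}/j^2}+e^{(\lambda d_j-1)\Delta_j}\Big).
\]
As $\Delta_j$ grows geometrically, this forces $\lambda d_j\ge1-j^{-2}$ for large $j$. That is,
\begin{equation}\label{e:step}
d_j\ge\frac{1-j^{-2}}{1+j^{-2}}\,d_{j-1}.
\end{equation}
In particular \eqref{e:start} holds with $j+1$ in place of $j$.

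Now $\sum_jd_j\Delta_j=\infty$, so \eqref{e:start} holds for infinitely many $j$. By induction, \eqref{e:start} and \eqref{e:step} hold for all large $j$. The infinite product of the factors in \eqref{e:step} is positive, so $\liminf d_j>0$. This contradicts $d_j\to0$.\qed

\begin{proof}[Proof of Theorem \ref{t:main}]
Under Assumption \ref{a:contra}, Proposition \ref{p:point} and Corollary \ref{c:infinite} give a singular point, placed at the origin, at which the hypotheses of Theorem \ref{t:uc} hold. Hence $H(r)=0$ for some $r>0$. This means that $\spt T\cap\bC_r$ lies in the graph of the $C^{2,\alpha}$ map $\ph_r$, and that $\cN(\ph_r)=0$. By the constancy theorem, $T$ equals $Q$ times this graph in $\bC_r$, and by Schauder theory the graph is of class $C^{3,\eps_0}$. So the origin is a regular point, a contradiction.
\end{proof}

\end{document}
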